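\documentclass[11pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\renewcommand{\O}{\mathcal{O}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ext}{Ext}
\numberwithin{equation}{section}

\title[Rational connectedness of moduli spaces of K3 surfaces]{The moduli spaces of K3 surfaces of genus at most 40 are rationally connected}
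\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the moduli space of polarized complex $K3$ surfaces of genus $g$ is rationally connected for every $g\le 40$ and for $g=42$. By work of Gritsenko, Hulek and Sankaran this fails for $g=41$, and for all $g\ge 43$ except possibly $45$, $46$ and $48$. The proof uses Noether--Lefschetz loci of $K3$ surfaces containing a chain of rational curves on a Fano threefold of genus $12$, and the way in which these loci cross themselves.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\cF_g$ be the moduli space of quasi-polarized complex $K3$ surfaces of genus $g$. A basic question is for which $g$ this space is close to being rational. Through the work of Mukai it is known to be unirational for $g\le 13$ and $g=16,18,20$, and he has announced the case $g=17$; see \cite[Section 7]{HS} for references. Unirationality also holds for $g=14$ \cite{Nuer,FV18}, for $g=22$ \cite{FV21}, and for $g=15,21$ by recent work of Meng \cite{Meng15,Meng21}. Each of these results rests on a construction special to the genus. There is also a numerical criterion for uniruledness \cite{Pet,BBFW}, which applies to $\cF_g$ only in small genus. We know of no published result giving even uniruledness for some $g\ge 23$.

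In the other direction, Gritsenko, Hulek and Sankaran \cite{GHS07} proved that $\cF_g$ has non-negative Kodaira dimension for $g=41,43,44,47$ and for $g\ge 49$. Our main result treats all the genera below this range. We call a variety rationally connected if its smooth projective models are.

\begin{maintheorem}
The moduli space $\cF_g$ is rationally connected for $2\le g\le 40$ and for $g=42$.
\end{maintheorem}

Thus $41$ is the first genus for which $\cF_g$ is not rationally connected, and the first for which its Kodaira dimension is non-negative. The question of rational connectedness is decided in every genus other than $45$, $46$ and $48$. We do not settle these three cases, and we do not prove unirationality.

Our starting point is the method of Hoff and Staglian\`o \cite{HS} (see also \cite{FHM}). One constructs $K3$ surfaces of small genus containing rational curves and then changes the polarization. This produces unirational Noether--Lefschetz loci in $\cF_g$ for large $g$. In general such a locus says nothing about $\cF_g$ itself, since every $\cF_g$ with $g\geq 3$ contains unirational divisors \cite{HS}. We show that certain loci of codimension $k=2$ or $3$ do control $\cF_g$. They are covered by the linear systems $\PP^k$ of hyperplane sections of a Fano threefold of genus $12$ through a chain of $k$ rational curves. The main point is that such a $\PP^k$ meets other branches of the same locus in $k+1$ linearly independent points. This bounds the order to which a tensor on $\cF_g$ with fixed poles can vanish along the locus. If $\cF_g$ were not rationally connected, tensors pulled back from the base of its maximal rationally connected fibration would violate the bound. Testing rational connectedness with such tensors, by means of \cite{GHS03,BDPP}, is an idea of Campana, Demailly and Peternell \cite{CDP}.

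Section \ref{prelim} collects the results that we quote, and Section \ref{overview} lists the loci. We prove that they are rationally connected in Section \ref{chains} and study their self-intersections in Section \ref{crossing}. The proof is completed in Section \ref{proof}.

\section{Moduli spaces and Mukai models}\label{prelim}

\subsection{Moduli spaces of lattice polarized $K3$ surfaces}\label{lattices}
Let $\Lambda$ be the $K3$ lattice, and let $M$ be an even lattice of signature $(1,r-1)$, $r\le 20$. We write $\ell(M)$ for the maximum, over all primes $p$, of the corank of its bilinear form modulo $p$. By \cite[Corollary 1.12.3, Theorem 1.14.4]{Nik}, a primitive embedding $M\subset\Lambda$ exists if $r+\ell(M)\le 21$, and it is unique up to $O(\Lambda)$ if $r+\ell(M)\le 20$. Given such an embedding, put
\[
D_M=\{\omega\in M^\perp\otimes\CC \;:\; \omega^2=0,\ \omega\cdot\bar\omega>0\}.
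\]
This is the affine cone over the period domain. It has two connected components, exchanged by complex conjugation. Let $G_M\subset O(\Lambda)$ be the subgroup fixing $M$ pointwise, and let $\cF^M=D_M/(\CC^*\times G_M)$.

If $r\le 4$, then $M^\perp$ contains a hyperbolic plane. Acting by $-1$ on this plane exchanges the two components of $D_M$, so $\cF^M$ is an irreducible normal variety. If $M=\ZZ H$ with $H^2=2g-2$, then $\cF^M=\cF_g$.

\subsection{$K3$ surfaces as sections of Mukai models}
A quasi-polarized $K3$ surface $(S,h)$ is \emph{Brill--Noether general} if $h^0(A)\,h^0(B)<h^0(h)$ whenever $h=A+B$ with $A,B\ne0$. We write $\bar S$ for the surface obtained by contracting the curves orthogonal to $h$. Let $\Sigma_9\subset\PP^{13}$ be the Lagrangian Grassmannian $LG(3,6)$, and let $\Sigma_{10}\subset\PP^{13}$ be the adjoint variety of $G_2$.

\begin{theorem}[{Mukai \cite[\S\S4--7]{Muk}; see also \cite[Theorem 1.5, \S5.3]{HS}}]\label{mukai}
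Let $(S,h)$ be a Brill--Noether general quasi-polarized $K3$ surface of genus $g$.
\begin{enumerate}[(i)]
\item If $g=9$ or $10$, then $\bar S$ is a linear section of $\Sigma_g$.
\item If $g=12$, then $\bar S$ is an anticanonical divisor of a smooth prime Fano threefold $X$ of genus $12$. The pair $(X,\bar S)$ is determined by $(S,h)$.
\end{enumerate}
\end{theorem}

In (ii), the threefold is recovered from the unique stable bundle on $S$ with Mukai vector $(3,h,4)$. We use this uniqueness only when $h$ is ample.

\subsection{Periods of anticanonical divisors}\label{periods}
Let $X$ be a smooth prime Fano threefold of genus $12$. Suppose that $f\in H^0(-K_X)$ defines a surface $\bar S$ whose only singularities are nodes $p_1,\dots,p_r$, where $r\ge0$. Let $S$ be its minimal resolution, with exceptional curves $\delta_1,\dots,\delta_r$. The residue of the meromorphic $3$-form $1/f$ is a holomorphic $2$-form $\omega_f$ on $S$, and
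\begin{equation}\label{scaling}
\omega_{cf}=c^{-1}\omega_f\qquad(c\in\CC^*).
\end{equation}

Let $\cU$ be the smooth germ of pairs $(X',f')$, where $X'$ lies in the Kuranishi family of $X$ and $f'\in H^0(-K_{X'})$ is close to $f$. The map from $\cU$ to the deformation space of $(\bar S,h)$ is a submersion. For $r=0$ this is due to Beauville \cite{Bea}. In general, the exact sequences
\begin{gather*}
H^0(\O_{\bar S}(h))\to\Ext^1(\Omega_{\bar S},\O_{\bar S})\to H^1(T_X|_{\bar S})\to0,\\
H^1(T_X)\to H^1(T_X|_{\bar S})\to H^2(\Omega_X^2)=\CC
\end{gather*}
show that the Kodaira--Spencer map has corank at most one, and its image lies in the hyperplane of polarized deformations.

Let $t_a$ be the smoothing parameter of $p_a$, regarded as a function on $\cU$. In the direction of $f'\in H^0(-K_X)$, its derivative is $f'(p_a)$ up to a non-zero factor. On the cover $\widetilde\cU\to\cU$ given by $t_a=s_a^2$, the family has a simultaneous resolution, which is versal for $(S,h)$ \cite{BW}. After choosing a marking, the local Torelli theorem and \eqref{scaling} show that the period map
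\[
\widetilde\cU\to D_{\ZZ h},\qquad (X',f')\mapsto\omega_{f'},
\]
is a submersion. The involution $s_a\mapsto-s_a$ corresponds to the reflection in $\delta_a$. In particular, $\omega\cdot\delta_a$ is a unit times $s_a$.

\section{Overview of the construction}\label{overview}

Let $a=(a_0\le\dots\le a_k)$ be a sequence of integers, and let $n\ge2$. Take symbols $h,\varepsilon_0,\dots,\varepsilon_k$ with
\[
h^2=2n,\qquad h\cdot\varepsilon_i=a_i,\qquad \varepsilon_i^2=-1,\qquad \varepsilon_i\cdot\varepsilon_j=0\quad(i\ne j).
\]
We denote by $M(2n;a)$ the lattice with basis $h$ and $C_i=\varepsilon_i-\varepsilon_{i-1}$, $1\le i\le k$. The \emph{simple roots} $C_i$ form a chain of type $A_k$, and $C_i$ has degree $h\cdot C_i=a_i-a_{i-1}$. We define $M(2n;a\,|\,b)$ in the same way, with two mutually orthogonal chains. These lattices are even and hyperbolic.

Let $x=(x_0\le\dots\le x_k)$ have the same sum as $a$, and put
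\begin{equation}\label{H}
H=h+\sum_i(a_i-x_i)\varepsilon_i\in M(2n;a).
\end{equation}
Then $H\cdot\varepsilon_i=x_i$ and $H^2=2n+|a|^2-|x|^2$, where $|a|^2=\sum a_i^2$. Hence
\begin{equation}\label{change}
M(2n;a)\cong M(2n+|a|^2-|x|^2;\,x).
\end{equation}

\begin{definition}
A pair $(a,x)$ of strictly increasing sequences of $k+1$ integers with the same sum is \emph{admissible} if
\begin{enumerate}[(i)]
\item $k\in\{2,3\}$ and $a_k-a_0=12-k$;
\item $x$ has both even and odd entries;
\item $22+|a|^2-|x|^2>0$.
\end{enumerate}
Its \emph{genus} $g$ is defined by $2g-2=22+|a|^2-|x|^2$.
\end{definition}

\begin{theorem}\label{criterion}
Let $(a,x)$ be an admissible pair of genus $g$, and let $P=M(22;a)$. If $\cF^P$ is rationally connected, then so is $\cF_g$.
\end{theorem}

\begin{table}[ht]
\begin{tabular}{|c||c|c||c|c||c|c|}
\hline
$a$ & $g$ & $x$ & $g$ & $x$ & $g$ & $x$\\ \hline\hline
$(0,1,8,9)$ & $42$ & $(3,4,5,6)$ & $38$ & $(2,4,5,7)$ & $36$ & $(2,3,6,7)$\\
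 & $34$ & $(2,3,5,8)$ & $32$ & $(1,4,5,8)$ & $30$ & $(1,3,6,8)$\\
 & $26$ & $(1,2,7,8)$ & $24$ & $(1,2,6,9)$ & $22$ & $(0,3,6,9)$\\
 & $20$ & $(1,2,5,10)$ & $18$ & $(0,2,7,9)$ & $14$ & $(1,2,4,11)$\\ \hline
$(0,1,7,9)$ & $37$ & $(2,4,5,6)$ & $31$ & $(2,3,4,8)$ & $28$ & $(1,3,5,8)$\\
 & $27$ & $(0,4,6,7)$ & $25$ & $(1,2,6,8)$ & $23$ & $(0,3,6,8)$\\
 & $19$ & $(0,2,7,8)$ & $17$ & $(0,2,6,9)$ & $16$ & $(-1,3,7,8)$\\
 & $15$ & $(0,3,4,10)$ & & & & \\ \hline
$(0,2,6,9)$ & $29$ & $(2,3,5,7)$ & & & & \\ \hline
$(0,9,10)$ & $40$ & $(5,6,8)$ & & & & \\ \hline
$(0,8,10)$ & $39$ & $(5,6,7)$ & & & & \\ \hline
$(0,6,10)$ & $35$ & $(4,5,7)$ & $33$ & $(3,6,7)$ & $21$ & $(1,6,9)$\\
 & $13$ & $(2,3,11)$ & & & & \\ \hline
\end{tabular}
\medskip
\caption{\label{pairs} Admissible pairs of genus $13\le g\le40$ and $g=42$.}
\end{table}

\begin{proposition}\label{six}
For each of the six sequences $a$ in Table \ref{pairs}, the space $\cF^{M(22;a)}$ is rationally connected.
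\end{proposition}

Since $\cF_g$ is unirational for $g\le12$, these two statements and Table \ref{pairs} prove the main theorem.

\begin{remark}
It is essential that the entries of $x$ be distinct. The pair $a=(0,9,10)$, $x=(5,7,7)$ satisfies all the other conditions and has genus $41$.
\end{remark}

\section{$K3$ surfaces containing chains of rational curves}\label{chains}

\subsection{Linear systems}
Let $M$ be one of the lattices $M(2n;a)$ or $M(2n;a\,|\,b)$, where no entry occurs three times in a sequence. Let $R\subset M$ be the lattice spanned by the simple roots, and let $e\in M\otimes\QQ$ be the orthogonal projection of $h$ to $R^\perp$.

Let $S$ be a $K3$ surface with $\Pic(S)\cong M$. Using the Weyl group and $-1$, we always choose this isomorphism so that $e$ is nef and the simple roots are effective. Since $e^\perp\cap M=R$, the simple roots are then the classes of smooth rational curves.

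\begin{lemma}\label{linear}
\begin{enumerate}[(i)]
\item The class $h$ is nef, and the curves orthogonal to it are the simple roots of degree $0$.
\item Let $\Gamma$ be the sum of some entire chains and of some simple roots of degree $0$ from the remaining chains. Let $c$ be $h\cdot\Gamma$ plus the number of connected components of $\Gamma$. If $c\le n+2$, then $h^0(h-\Gamma)=n+2-c$.
\item $(S,h)$ is Brill--Noether general.
\end{enumerate}
\end{lemma}

\begin{proof}
We write $|\beta|^2=-\beta^2$ for $\beta\in R\otimes\QQ$. For $B\in M$, let $m(B)$ be the coefficient of $h$ in $B$. An irreducible curve $B$ has $m(B)\ge0$, with equality only if it is a simple root.

(i) Write $h=e+\beta_0$, so that $|\beta_0|^2=e^2-2n$. Let $B=me+\beta$ be an irreducible curve with $m\ge1$. Then $|\beta|^2\le m^2e^2+2$, and
\[
|\beta_0|^2|\beta|^2\le(e^2-2n)(m^2e^2+2)<(me^2)^2 .
\]
Hence $h\cdot B>0$.

(ii) For $\beta\in R$ put $q(\beta)=h\cdot\beta+|\beta|^2/2$, so that $\chi(h-\beta)=n+2-q(\beta)$. We have $q(\Gamma)=c$ and $h^2(h-\Gamma)=0$, so $h^0(h-\Gamma)\ge n+2-c$.

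Suppose that $|h-\Gamma|$ is not empty. Each member is $B+\alpha$, with $B$ irreducible, $m(B)=1$, and $\alpha\in R$ effective. For a very general member, $\alpha$ is fixed, and so
\[
h^0(h-\Gamma)=h^0(B)=n+2-q(\Gamma+\alpha).
\]
Each connected component of the support of $\Gamma+\alpha$ contributes to $q(\Gamma+\alpha)$ at least one plus its reduced degree. If it contains $t$ simple roots of degree $0$, then this degree is at least $t-1$, because no two such roots are adjacent. Therefore $q(\Gamma+\alpha)\ge c$.

(iii) For $\Gamma=0$, the argument above gives $\alpha=0$. So $|h|$ has no fixed component. If $h=A+B$ with $A$ and $B$ effective and non-zero, then one of them, say $A$, lies in $R$. Thus $h^0(A)=1$ and $h^0(B)<h^0(h)$.
\end{proof}

\subsection{Chains in homogeneous spaces}

\begin{proposition}\label{unirational}
Let $M$ be $M(2n;a)$ or $M(2n;a\,|\,b)$, of rank at most $4$, with $n\in\{8,9\}$ and with strictly increasing sequences. Suppose that the total degree of the chains plus their number is at most $n+2$. Then $\cF^M$ is unirational.
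\end{proposition}

\begin{proof}
Let $\Sigma=\Sigma_{n+1}$. The space of maps $\PP^1\to\Sigma$ of a given degree is irreducible and rational, since $\Sigma$ is homogeneous \cite{KP}. Evaluation at a point of $\PP^1$ makes it a Zariski locally trivial fibration over $\Sigma$, whose fibre is therefore irreducible and unirational. Adding one component at a time, we see that the space of maps to $\Sigma$ from a disjoint union of chains, with prescribed degrees on the components, is irreducible and unirational.

Take the degrees prescribed by $M$. Consider the open set of embeddings $\Gamma\subset\Sigma$ for which $H^0(\O_\Sigma(1))\to H^0(\O_\Gamma(1))$ is surjective. Over it, the subspaces $\PP^{n+1}\supset\Gamma$ form a Grassmann bundle. Let $I$ be the open subset of this bundle where $\Sigma\cap\PP^{n+1}$ is a smooth surface. By Lemma \ref{linear} and Theorem \ref{mukai}, every $K3$ surface with Picard lattice $M$ occurs in $I$, together with its chains. So $I$ is non-empty and unirational, and its period map to $\cF^M$ is dominant.
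\end{proof}

\subsection{Nodal $K3$ surfaces}

\begin{lemma}\label{node}
Let $a=(a_0<a_1<a_2)$ with $a_2-a_0=10$, and let $a^+$ be obtained from $a$ by repeating one entry. Put $P=M(22;a)$ and $P^+=M(22;a^+)$. If $\cF^{P^+}$ is rationally connected, then so is $\cF^P$.
\end{lemma}

\begin{proof}
Let $\Pic(S)=P^+$. The chain $\Gamma$ on $S$ consists of two curves $C_1,C_2$ of positive degree and a curve $\delta$ of degree $0$. By Theorem \ref{mukai}, the one-nodal surface $\bar S$ is defined by a section $f$ of $-K_X$ on a smooth threefold $X$.

We have $(h-\Gamma)^2=0$ and $h^0(h-\Gamma)=2$. By the proof of Lemma \ref{linear}, any fixed component of $|h-\Gamma|$ is a simple root, and $h-\Gamma$ has non-negative degree on all simple roots. So $h-\Gamma$ is nef and defines an elliptic pencil. Choose $f'\in H^0(-K_X)$ cutting out on $S$ the sum of $\Gamma$ and a smooth elliptic curve.

The differentials $df$ and $df'$ are independent at all but finitely many points of the curve $f=f'=0$. They never vanish together on this curve. Indeed, $df$ vanishes only at the node, and $df'\ne0$ there because $\delta$ has multiplicity one in $\Gamma$. Hence the general member of the pencil $\langle f,f'\rangle$ is smooth. It contains the images of $C_1$ and $C_2$, which are smooth rational curves meeting transversally at one point. Their classes specialize to $C_1$ and $C_2$ modulo $\delta$, so together with $h$ they span a primitive copy of $P$.

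The pencil thus gives a rational curve in $\cF^P$. It passes through the image of $S$ under the map $\cF^{P^+}\to\cF^P$ induced by one of countably many embeddings $P\subset P^+$ preserving $h$. It is not contained in the image of this map, since $h$ is ample on its general member.

By countability, there are a rationally connected prime divisor $E\subset\cF^P$ and an irreducible family of rational curves which pass through the general point of $E$ and do not lie in $E$. These curves cover $\cF^P$. The maximal rationally connected fibration of $\cF^P$ contracts the general one. It is also defined at the general point of $E$, and it is constant on $E$. So it is constant.
\end{proof}

\begin{proof}[Proof of Proposition \ref{six}]
By \eqref{change} we have
\begin{align*}
M(22;0,1,8,9)&\cong M(18;0,1,7,10), & M(22;0,9,10,10)&\cong M(18;2,4,11,12),\\
M(22;0,1,7,9)&\cong M(18;-1,2,7,9), & M(22;0,8,8,10)&\cong M(16;2,3,10,11),\\
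M(22;0,2,6,9)&\cong M(18;0,3,4,10).
\end{align*}
In $M(22;0,6,6,10)$, let $C_1,\delta,C_2$ be the simple roots, of degrees $6,0,4$. Put
\[
r=h-2C_1+2C_2,\qquad h'=4r+C_1-2\delta-4C_2 .
\]
Then $h',\delta,C_2,r$ is a basis, and
\[
r^2=-2,\quad r\cdot\delta=r\cdot C_2=0,\quad h'^2=18,\quad h'\cdot\delta=1,\quad h'\cdot C_2=6,\quad h'\cdot r=2 .
\]
Hence $M(22;0,6,6,10)\cong M(18;0,1,7\,|\,0,2)$.

Proposition \ref{unirational} applies to the right-hand side of each of these six isomorphisms. This settles the three sequences of length four, and Lemma \ref{node} settles the three of length three.
\end{proof}

\section{Self-intersections of the Noether--Lefschetz loci}\label{crossing}

From now on $(a,x)$ is an admissible pair, $P=M(22;a)$, and $H\in P$ is the primitive class \eqref{H}. We put $\Gamma=C_1+\dots+C_k$.

Let $b$ be a sequence of $k(k+1)+1$ integers whose successive differences are those of $x$, repeated $k+1$ times. Put
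\[
M=M(22;a\,|\,b)\supset P .
\]
The second chain of $M$ is divided into $k+1$ consecutive blocks $L_{i,1},\dots,L_{i,k}$, for $0\le i\le k$. Since $H-h$ lies in the span of the first chain,
\[
H\cdot L_{i,c}=h\cdot L_{i,c}=x_c-x_{c-1}=H\cdot C_c .
\]
So $P_i=\langle H,L_{i,1},\dots,L_{i,k}\rangle$ is a primitive sublattice of $M$, and there is an isometry $P\to P_i$ fixing $H$.

A root lattice of type $A$ has corank at most one modulo any prime, so $\ell(M)\le3$. The rank of $M$ is $9$ or $16$. Hence $M$ has a unique primitive embedding in $\Lambda$, which we fix. By Section \ref{lattices}, the isometries $P\to P_i$ extend to elements of $G_{\ZZ H}$ preserving each component of $D_{\ZZ H}$. Thus $D_P$ and the $D_{P_i}$ are branches of the same Noether--Lefschetz locus in $\cF_g$.

Let $\Pic(S)=M$. By Lemma \ref{linear} and Theorem \ref{mukai}, $S$ is defined by a section $f$ of $-K_X$ on a smooth threefold $X$. Since $h^0(S,h-\Gamma)=k$, the space
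\[
V=H^0(X,\mathcal I_\Gamma(-K_X))
\]
has dimension $k+1$. We consider the following condition on $S$.
\begin{itemize}
\item[$(\ast_i)$] The $k$ functions $f'\mapsto\omega_{f'}\cdot L_{i,c}$, defined near $f$ in $V$, have independent differentials at $f$.
\end{itemize}

\begin{lemma}\label{transversal}
A very general $K3$ surface with Picard lattice $M$ satisfies $(\ast_i)$ for all $0\le i\le k$.
\end{lemma}

\begin{proof}
Let $\Omega\subset D_M$ be the set of periods with Picard lattice exactly $M$. It is the complement of countably many hypersurfaces, so it meets each component of $D_M$ in a dense connected set. Since $X$ is determined by $S$, condition $(\ast_i)$ depends only on the period. It is invariant under complex conjugation. By Section \ref{periods}, near each point of $\Omega$ it is given by the non-vanishing of a holomorphic function on $D_M$. It therefore suffices to verify $(\ast_i)$ at one point of $\Omega$, for each $i$ separately. We do this near a surface with $k$ nodes.

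\emph{Step 1: the nodal surface.} The $i$-th block involves $k+1$ entries of $b$, which form a translate of $x$. Let $b^+$ be obtained from $b$ by repeating $k$ of these entries, and put $M^+=M(22;a\,|\,b^+)$. It contains $M$ as a primitive sublattice. Let $\delta_1,\dots,\delta_k$ be its simple roots of degree $0$.

Denote by $\varepsilon_1,\dots,\varepsilon_k$ the symbols in $M$ of the repeated entries, and by $\varepsilon_0$ that of the remaining entry of the block. The classes $\varepsilon_c-\varepsilon_0$ span the same lattice as the $L_{i,c}$. Moreover, $(\varepsilon_c-\varepsilon_0)\cdot\delta_d$ is $\pm1$ if $c=d$ and $0$ otherwise. Hence
\begin{equation}\label{det}
\det\,(L_{i,c}\cdot\delta_d)_{c,d}\ne0 .
\end{equation}

We claim that $b^+$ can be chosen so that $M^+$ embeds primitively in $\Lambda$. For $k=2$ the rank is $11$ and $\ell(M^+)\le3$, so any choice works. For $k=3$ the rank is $19$, and the chains span $A_3\oplus A_{15}$. This lattice is non-degenerate modulo odd primes. Modulo $2$, its radical is spanned by two vectors whose products with $h$ are the sums of the entries of $a$ and of $b^+$. Since $x$ has entries of both parities, we can choose the repeated entries so that the second sum is odd. Then $M^+$ has corank one modulo $2$, and $\ell(M^+)=1$. This proves the claim. By uniqueness, we may assume that the embedding of $M^+$ extends that of $M$.

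\emph{Step 2: the differentials.} Let $\Pic(S^+)=M^+$. Its contraction is defined by a section $f$ on a smooth threefold $X$, and has $k$ nodes $p_1,\dots,p_k$ away from $\Gamma$. Define $V$ as before. By Lemma \ref{linear},
\[
h^0(h-\Gamma)=k,\qquad h^0(h-\Gamma-\delta_1-\dots-\delta_k)=0 .
\]
So evaluation at the nodes is an isomorphism $V/\CC f\to\CC^k$.

We use the notation of Section \ref{periods}. The functions $t_1,\dots,t_k$ have independent differentials on $V$, and their common zero locus near $f$ is the line $\CC f$. Thus the preimage $\widetilde V\subset\widetilde\cU$ of $V$ is smooth. Its coordinates are $s_1,\dots,s_k$ and a coordinate along $\CC f$.

Write a class $L\in M^+$ as $L=L'-\frac12\sum_d(L\cdot\delta_d)\delta_d$, with $L'$ orthogonal to all the $\delta_d$. The function $\omega\cdot L'$ on $\widetilde V$ is even in each $s_d$ and vanishes along $\CC f$. So its differential at $f$ is zero, and
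\[
d(\omega\cdot L)=-\tfrac12\sum_d(L\cdot\delta_d)\,d(\omega\cdot\delta_d)
\]
on the tangent space of $\widetilde V$ at $f$. Since $\omega\cdot\delta_d$ is a unit times $s_d$, \eqref{det} shows that the differentials of the $\omega\cdot L_{i,c}$ are independent there.

\emph{Step 3: smoothing the nodes.} The curve $\Gamma$ deforms over the preimage of $D_P$ in $\widetilde\cU$. It continues to impose independent conditions on $|-K_X|$, so $V$ and $\widetilde V$ deform with it, and the differentials remain independent. Since the period map is a submersion, there are nearby points with period in $\Omega$. At these points $\widetilde\cU\to\cU$ is unramified, so $(\ast_i)$ holds.
\end{proof}

\begin{proposition}\label{family}
There is a family $(X_w,\Gamma_w)$ of Fano threefolds with chains of rational curves, over a ball $W$, with the following properties. The spaces $V_w=H^0(\mathcal I_{\Gamma_w}(-K_{X_w}))$ form a vector bundle $\cV\to W$ of rank $k+1$. On the dense open set $\cV^\circ$ of smooth surfaces, the multivalued period map $\cV^\circ\to D_P$ has monodromy in $G_P$, and
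\begin{enumerate}[(i)]
\item the period map is generically a submersion;
\item $\cV$ has a holomorphic frame $f_0,\dots,f_k$ with values in $\cV^\circ$ such that, for a suitable branch of the period map, $\omega_{f_i(w)}\in D_P\cap D_{P_i}$ for all $w$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $S=\{f=0\}\subset X$ as in Lemma \ref{transversal}. Let $W_0\subset\cU$ be the preimage of $D_P$. It is smooth, and $\Gamma$ deforms over it. This defines a bundle $\cV$ over $W_0$. Each smooth member carries the classes $h,C_1,\dots,C_k$, so its period lies in $D_P$ and the monodromy fixes $P$. The period map is a submersion at $f$, because its restriction to the tautological section $W_0\subset\cV$ is one. This gives (i).

Choose local coordinates $(w,y)$ on $\PP(\cV)$ at $[f]$, where $y\in\CC^k$ is an affine coordinate on the fibres. By $(\ast_i)$, the equations $\omega\cdot L_{i,1}=\dots=\omega\cdot L_{i,k}=0$ define a graph $y=\varphi_i(w)$. The $k(k+1)$ classes $L_{i,c}$ are independent modulo $P$, so the corresponding functions have independent differentials on $D_P$. Hence the $k+1$ graphs meet transversally. Equivalently,
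\[
(\varphi_1-\varphi_0,\dots,\varphi_k-\varphi_0)\colon W_0\to(\CC^k)^k
\]
is a submersion. There is therefore a small ball $W\subset W_0$ on which $\varphi_0(w),\dots,\varphi_k(w)$ are affinely independent. Lifting these points to $\cV$ gives (ii).
\end{proof}

\section{The rational connectedness of $\cF_g$}\label{proof}

\subsection{Orders of vanishing of tensors}
By a tensor on a complex manifold we mean a section of a tensor power of the cotangent bundle. Let $B$ be a connected submanifold, given by $u=0$ in local coordinates $(u,v)$. Give weight $1$ to the $u_c$ and $du_c$, and weight $0$ to the $v_c$ and $dv_c$. The \emph{order} of a non-zero holomorphic tensor along $B$ is the lowest weight $\nu$ that occurs in it. Equivalently, it is the largest $\nu$ such that the tensor lies in the $\nu$-th power of the ideal generated by the $u_c$ and $du_c$. So it does not depend on the coordinates. The part of weight $\nu$ is a well-defined tensor on the total space of the normal bundle of $B$, which we call the \emph{leading term}.

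Let $D$ be the component of $D_{\ZZ H}$ containing the periods of $\cV^\circ$, and put $B=D_P\cap D$. The space $N=(P\cap H^\perp)\otimes\CC$ has dimension $k$, and $|u|^2=-u\cdot\bar u$ is a positive definite Hermitian form on it. The orthogonal projection $u\colon D\to N$ is an equation for $B$. It identifies the normal bundle with $B\times N$.

Let $Y$ be a smooth projective variety with a birational morphism to the Baily--Borel compactification $\cF_g^*$, and let $q\colon D\dashrightarrow Y$ be the natural meromorphic map. A modular form of weight $j$ is an invariant holomorphic function on $D$ which is homogeneous of degree $-j$. For sufficiently divisible $j$, these are the sections of a very ample line bundle on $\cF_g^*$.

Fix an effective divisor $A$ on $Y$. Choose a non-zero cusp form $F_1$ and a non-zero modular form $F_2$ whose divisor on $Y$ is at least $A$, both of sufficiently divisible weight. Let $j$ be the weight of $F=F_1F_2$. For any $p\ge1$ and any non-zero
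\[
s\in H^0\big(Y,(\Omega_Y^1)^{\otimes p}(A)\big),\qquad\text{put}\qquad\sigma=F\cdot q^*s .
\]
Since $q$ is holomorphic outside a set of codimension two, $\sigma$ is a holomorphic tensor on $D$. It is homogeneous of degree $-j$, and it is invariant under the stabilizer of $D$ in $G_{\ZZ H}$. Let $\nu$ be its order along $B$, and let $\tau$ be its leading term.

The stabilizer of $B$ in $G_P$ acts trivially on $N$ and preserves $\tau$. So $\tau$ pulls back under the period map to a single-valued tensor $\tau_\cV$ on $\cV^\circ\times N$. It is non-zero by Proposition \ref{family}(i), and it is polynomial in $u$.

\begin{lemma}\label{extension}
The tensor $\tau_\cV$ extends holomorphically to $\cV\times N$.
\end{lemma}

\begin{proof}
By Hartogs' theorem, it suffices to work near a point $(w,f)$ with $f\ne0$ at which $\cV\setminus\cV^\circ$ is a smooth hypersurface. Let $U$ be a small polydisc around this point such that $U^\circ=U\cap\cV^\circ$ is the complement of a coordinate hyperplane. Let $\gamma\in G_P$ be the local monodromy.

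Since $\Pic(X_w)=\ZZ K_{X_w}$, the surface $f=0$ is reduced. Integrating over a neighbourhood of one of its smooth points shows, after shrinking $U$, that there is $c>0$ with
\begin{equation}\label{lower}
\omega_{f'}\cdot\bar\omega_{f'}=\int\omega_{f'}\wedge\bar\omega_{f'}\ge c\qquad\text{on }U^\circ .
\end{equation}

The closure of $B/\CC^*$ in its quadric is homeomorphic to a closed ball. By Brouwer's theorem, $\gamma$ has a fixed point $[\omega_0]$ in it. We claim that
\begin{equation}\label{angle}
|\omega\cdot\omega_0|\le|\omega\cdot\bar\omega_0|\ne0\qquad\text{for all }\omega\in B .
\end{equation}
The real vectors in $P^\perp$ orthogonal to $\omega$ form a negative definite space. If $\omega_1\in B$ satisfied $|\omega\cdot\omega_1|=|\omega\cdot\bar\omega_1|$, then the positive plane of $\omega_1$ would meet this space non-trivially, which is impossible. Since $B$ is connected and contains $\omega$, it follows that $|\omega\cdot\omega_1|<|\omega\cdot\bar\omega_1|$ for all $\omega_1\in B$. Passing to the limit gives the inequality in \eqref{angle}. Both sides cannot vanish, because $\omega_0\cdot\bar\omega_0\ge0$.

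Put $\eta=\bar\omega_0/(\omega\cdot\bar\omega_0)$, and define
\[
\Psi(\omega,u)=\omega+u-\tfrac12(u\cdot u)\,\eta,\qquad(\omega,u)\in B\times N .
\]
This vector is isotropic and orthogonal to $H$, and $\Psi(\gamma\omega,u)=\gamma\Psi(\omega,u)$. By \eqref{angle},
\[
\Psi\cdot\bar\Psi\ge\omega\cdot\bar\omega-2|u|^2 .
\]
Let $N_0\subset N$ be the ball $|u|^2<c/4$. By \eqref{lower}, the expression $\Psi(\omega_{f'},u)$ defines a multivalued map $U^\circ\times N_0\to D$ with $\Psi\cdot\bar\Psi\ge c/2$. It induces a single-valued, locally liftable map
\[
\Phi\colon U^\circ\times N_0\to\cF_g,
\]
which is generically a submersion. By Borel's extension theorem \cite{Bor}, applied after a finite cyclic cover, $\Phi$ extends to a holomorphic map $U\times N_0\to\cF_g^*$. So it defines a meromorphic map $U\times N_0\dashrightarrow Y$.

Near any point of $\cF_g^*$ there is a non-vanishing modular form $F_0$ of the same weight as $F_2$. Over such a neighbourhood $(F_2/F_0)s$ is regular on $Y$, so its pull-back under $\Phi$ is holomorphic. The pull-back of $\sigma$ is
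\[
(F_1F_0)(\Psi)\cdot\Phi^*\big((F_2/F_0)s\big).
\]
The cusp form $F_1F_0$ has bounded Petersson norm, and $\Psi\cdot\bar\Psi\ge c/2$. Hence the first factor is bounded, and it extends holomorphically. So the pull-back of $\sigma$ is holomorphic on $U\times N_0$.

Finally, $\Psi$ induces the identity on $B$ and on its normal bundle. The part of weight $\nu$ in $(u,du)$ of this pull-back is therefore $\tau_\cV$.
\end{proof}

\begin{proposition}\label{bound}
We have $\nu\le kj$. In particular, $\nu$ is bounded independently of $p$ and $s$.
\end{proposition}

\begin{proof}
Write the points of $\cV$ as $\sum_{i=0}^ky_if_i(w)$, using the frame of Proposition \ref{family}. The tensor $\tau$ is homogeneous of degree $-j$ in $(\omega,u)$ and of degree $\nu$ in $u$. So it has degree $-j-\nu$ in $\omega$. By \eqref{scaling} and Lemma \ref{extension}, $\tau_\cV$ is polynomial in the $y_i$ and $dy_i$, and homogeneous of degree $\nu+j$ in them. Choose a term that occurs in it, and let $e_i$ be its degree in $(y_i,dy_i)$. Then
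\[
e_0+\dots+e_k=\nu+j .
\]

By invariance, $\sigma$ also has order $\nu$ along $D_{P_i}\cap D$. This submanifold meets $B$ transversally, because $P+P_i$ has rank $2k+1$. Near a common point, choose coordinates $(u,u',v)$ in which the two submanifolds are $u=0$ and $u'=0$. Every term of $\sigma$ has weight at least $\nu$ in $(u',du')$, so the same holds for $\tau$. Thus $\tau$ has order at least $\nu$ along $(B\cap D_{P_i})\times N$.

By Proposition \ref{family}(ii), $\tau_\cV$ has order at least $\nu$ along the locus where $y_l=0$ for all $l\ne i$. This means that $\sum_{l\ne i}e_l\ge\nu$, that is, $e_i\le j$. Summing over $i$ gives $\nu+j\le(k+1)j$.
\end{proof}

\subsection{Proof of Theorem \ref{criterion}}
Choose $Y$ so that its maximal rationally connected fibration is a morphism $\pi\colon Y\to Z$ to a smooth projective variety. Suppose that $z=\dim Z>0$. Then $Z$ is not uniruled \cite{GHS03}, so $K_Z$ is pseudo-effective \cite{BDPP}. By \cite[Corollary 11.2.13]{Laz}, there is an effective ample divisor $A_Z$ such that $mK_Z+A_Z$ has a non-zero section $\theta_m$ for every $m\ge1$. Take $A=\pi^*A_Z$, choose $F$ as above, and put
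\[
s_m=\pi^*\theta_m\in H^0\big(Y,(\Omega^1_Y)^{\otimes mz}(A)\big),\qquad\sigma_m=F\cdot q^*s_m .
\]
We show that $\sigma_m$ has order at least $m$ along $B$. For $m>kj$ this contradicts Proposition \ref{bound}.

Let $\widehat D$ be the blow-up of $D$ along $B$, with exceptional divisor $E=B\times\PP(N)$. The meromorphic map $\widehat D\dashrightarrow Y$ is holomorphic at the general point of $E$. Let $\rho\colon\widehat D\dashrightarrow Z$ be its composition with $\pi$.

We claim that $\rho|_E$ has generic rank less than $z$. Suppose not. Since $Z$ is not uniruled, $\rho|_E$ is constant on the general fibre $\PP(N)$. It then comes from a meromorphic map $B\dashrightarrow Z$ of rank $z$, invariant under $\CC^*$ and under the stabilizer of $B$ in $G_P$. This is a meromorphic map on $\cF^P$. It is rational, because the Baily--Borel boundary of $\cF^P$ has codimension at least two. So $\cF^P$ dominates $Z$, which is impossible because $\cF^P$ is rationally connected. This proves the claim.

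Let $t$ be a local equation of $E$ at a general point. By the claim, the pull-back of a local holomorphic $z$-form on $Z$ restricts to zero on $E$. It therefore lies in the ideal generated by $t$ and $dt$. Locally, $\theta_m$ is the $m$-th tensor power of such a form times a function with poles bounded by $A_Z$, and $F$ cancels these poles. Hence the pull-back of $\sigma_m$ to $\widehat D$ has order at least $m$ along $E$.

In a chart of the blow-up we have $u=t\,(1,v_2,\dots,v_k)$. This substitution takes a non-zero tensor of pure weight $\nu$ in $(u,du)$ to a non-zero tensor of pure weight $\nu$ in $(t,dt)$. So the order along $E$ equals the order of $\sigma_m$ along $B$, and we have the required contradiction.

Therefore $Z$ is a point, and $\cF_g$ is rationally connected. \qed

\section{The birational type of the moduli space of $K3$ surfaces: an overview}

The following table combines the main theorem with the results recalled in the introduction.

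\begin{center}
\begin{tabular}{|c|l|l|}
\hline
genus $g$ & property of $\cF_g$ & reference\\ \hline\hline
$2,\dots,14,\ 16,\ 18,\ 20,\ 22$ & unirational & see \cite[Section 7]{HS}\\ \hline
$15,\ 21$ & unirational & \cite{Meng15,Meng21}\\ \hline
$17,\ 19,\ 23,\dots,40,\ 42$ & rationally connected & this paper\\ \hline
$45,\ 46,\ 48$ & not decided here & \\ \hline
$41,\ 43,\ 44,\ 47$ and $g\ge49$ & $\kappa(\cF_g)\ge0$ & \cite{GHS07}\\ \hline
\end{tabular}
\end{center}

\end{document}
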